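\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\C}{\mathcal C}

\title{Local geodesics and linear time algorithms in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the word problem in the mapping class group of any compact orientable surface, and hence in each braid group, can be solved in linear time on a pointer machine. The same bound holds for determining the Nielsen--Thurston type, for deciding membership in a stable subgroup, and for computing exact distances in the curve graph. To obtain these results we develop a version of Dehn's algorithm that runs in the curve graph. It rests on the fact that, for a product of sufficiently complicated reducible mapping classes, distance in the curve graph is determined by the supports of the factors.
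\end{abstract}

\maketitle

\section{Introduction}

Much of the algorithmic theory of hyperbolic groups comes from one fact: a path that is efficient at a fixed scale is efficient at all scales. This is why their geodesics form a regular language. It is also why Dehn's algorithm, which only ever shortens subwords of bounded length, solves their word problem in linear time \cite{DA}.

In a mapping class group the same principle holds for Morse quasi-geodesics \cite{RST}. Cordes, Russell, Spriano, and Zalloum used it to build regular languages for Morse geodesics and for stable subgroups, and they asked what can be deduced about the complexity of the membership problem \cite[Problem 3]{CRSZ}. The obstacle is that an input word need not be Morse. It may wander through product regions, where letters that cancel can be arbitrarily far apart. For the trivial subgroup one is asking for the complexity of the word problem, a question raised by Farb \cite[Section 3]{FarbProblems}. In this paper we give a local-to-global algorithm that applies to all words, and we use it to obtain optimal bounds for both problems.

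\subsection{Statement of Results}
Let $S$ be a compact connected oriented surface, possibly with boundary and marked points, and let $\Mod(S)$ be its mapping class group. Throughout, $S$ and a finite generating set are fixed, and the input is a word of length $n$ representing an element $g$. Time is measured on a pointer machine; see Subsection \ref{subsec:model}. In particular our bounds hold on a random access machine, and they make no use of unit cost multiplication or bit operations.

\begin{introthm}[The word problem]\label{thm:word}
The word problem in $\Mod(S)$ can be solved in time $O(n)$.
\end{introthm}

This bound passes to finitely generated subgroups, whether or not they are distorted.

\begin{introcor}[Braid groups and other subgroups]\label{cor:braid}
Each braid group, each handlebody group, and each Torelli group of genus at least three has word problem solvable in time $O(n)$.
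\end{introcor}

The algorithm keeps track of a path in the curve graph $\C(S)$, so it carries dynamical and metric information as well. We write $\xi(S)=3\,\mathrm{genus}(S)-3+k$, where $k$ is the total number of boundary components and marked points.

\begin{introthm}[Nielsen--Thurston classification]\label{thm:NT}
If $\xi(S)\geq1$, one can decide in time $O(n)$ whether $g$ is periodic, reducible of infinite order, or pseudo-Anosov on the interior of $S$.
\end{introthm}

\begin{introthm}[Distance in the curve graph]\label{thm:distance}
Suppose $\xi(S)\geq1$ and fix two curves $a,a'$. The exact distance between $a$ and $ga'$ in $\C(S)$ can be computed in time $O(n)$.
\end{introthm}

Our last result answers the question of Cordes, Russell, Spriano, and Zalloum for mapping class groups. Some restriction on the group is necessary, since Ragosta has found a Morse local-to-global group containing a stable subgroup with undecidable membership problem \cite{Ragosta}.

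\begin{introthm}[Membership in stable subgroups]\label{thm:membership}
Suppose $S$ has no boundary and $\xi(S)\geq2$. For each stable subgroup $H<\Mod(S)$, one can decide in time $O(n)$ whether $g\in H$ and, if so, write $g$ as a word in the generators of $H$.
\end{introthm}

\subsection{Outline of the proofs}
The curve graph is hyperbolic, so one would like to run Dehn's algorithm there. However, it is locally infinite. A path of bounded length corresponds to a product of boundedly many reducible mapping classes, and each factor may hold as much information as the whole input. We must therefore shorten such a path without reading its factors.

We store each factor in the data structure for its own support, which is available by induction on complexity. If the support of one factor lies in the support of another, and commutations bring the two together, we multiply them. If a factor has a short path in its own curve graph, we break it into factors with smaller supports. These operations stop after a bounded number of steps. At that point every support that is not a boundary annulus has a large subsurface projection, and the bounded geodesic image theorem shows that \emph{one formula, depending only on the supports, produces a geodesic for all values of the factors} (Theorem \ref{thm:shape}). The path can thus be straightened by consulting a finite table and moving pointers.

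Straightening destroys the old path even when it was already geodesic, and this can slowly spoil the neighboring parts of the path. We control the damage with a counter at each junction. A junction is straightened after being disturbed three times, and doing so disturbs only two others. The result is a representation of mapping classes in which multiplication has constant amortized cost (Theorem \ref{thm:records}).

\subsection{A comparison with earlier algorithms}
Quadratic solutions to the word problem follow from the automatic structures of Thurston for braid groups \cite{ECHLPT} and of Mosher for mapping class groups \cite{Mosher}. The best previous bound known to us is $O(n\log^3n)$, due to Bell and Schleimer \cite{BS}, who use fast arithmetic on the coordinates of curves. Their bound counts bit operations, while ours counts pointer operations. If each pointer operation is charged the length of an address, our bound becomes $O(n\log n)$. A random access model is also used in the linear time solution of the conjugacy problem for hyperbolic groups \cite{EH}.

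For the Nielsen--Thurston type, Calvez gave a quadratic algorithm for braids \cite{Calvez}. Bell and Webb gave polynomial algorithms for the type and for distance in the curve graph \cite{BW}, and Margalit, Strenner, Taylor, and Yurtta\c{s} compute the foliations of a pseudo-Anosov class in quadratic time \cite{MSTY}.

Our method is closer to Wrathall's algorithm for right-angled Artin groups \cite{Wrathall} and to Farb's algorithm for relatively hyperbolic groups, which shortens paths in a coned-off Cayley graph \cite{FarbRH}. The proof of Lemma \ref{lem:large} adapts an induction of Clay, Leininger, and Mangahas \cite{CLM}. Ordinary length-reducing rewriting cannot work here: Goodman and Shapiro showed that it fails, even with auxiliary letters, whenever an infinite subgroup commutes with a subgroup of exponential growth \cite{GS}.

\subsection{Open Problems}

\begin{problem}
We use pointers to move long lists in a single step. Does Theorem \ref{thm:word} hold on a multitape Turing machine?
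\end{problem}

\begin{problem}
Can the conjugacy problem in $\Mod(S)$ be solved in linear time? The proof of Theorem \ref{thm:NT} provides cyclic reduction, but we have no substitute for the string matching used in \cite{EH}.
\end{problem}

\begin{problem}
Our algorithms contain finite tables that depend on $S$. We prove that these tables exist without estimating their size. How must the constants grow with $\xi(S)$?
\end{problem}

\subsection{Outline of the paper}
Section \ref{sec:background} fixes the model of computation and recalls what we need about curve graphs. Section \ref{sec:shape} contains the geometric argument and Section \ref{sec:records} builds the data structure. Section \ref{sec:word} proves Theorems \ref{thm:word} and \ref{thm:NT}. Section \ref{sec:applications} proves Theorems \ref{thm:distance} and \ref{thm:membership}.

\section{Background}\label{sec:background}

\subsection{Pointer machines and amortized cost}\label{subsec:model}
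A pointer machine has a finite program, finitely many pointer registers, and a memory made of cells. Each cell holds a symbol from a finite alphabet and a fixed number of pointers to cells. In one step the machine can read an input letter, write an output letter, create a cell, read or change one field of a cell pointed to by a register, or compare two pointers. Doubly linked lists can be concatenated, or edited at a given cell, in $O(1)$ steps. Any function on a finite set can be built into the program.

We use the potential method \cite{Tarjan}. Each stored object has a non-negative \emph{potential}. The \emph{amortized cost} of an operation is its number of steps plus the change in total potential. Starting from empty memory, the running time of a sequence of operations is at most the sum of their amortized costs. Operations consume their arguments, and nothing is copied unless we say so.

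\subsection{Surfaces, domains, and charts}
Our reference for mapping class groups is \cite{primer}. We parametrize the boundary components of each surface compatibly with its orientation. Let $M(S)$ be the group of isotopy classes of orientation preserving homeomorphisms that permute the marked points and the parametrized boundary components. Let $P(S)$ be the finite index subgroup for which these permutations are trivial. Then $P(S)\leq\Mod(S)\leq M(S)$.

Call $S$ \emph{large} if $\xi(S)\geq1$. A \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves. Annuli have no marked points, and we assign them complexity $\xi=0$.

\begin{definition}[Domains and charts]
A \emph{domain} of a large surface $S$ is an isotopy class of subsurfaces, other than that of $S$, which are large or annular and whose boundary components are curves or are parallel to components of $\partial S$. An annulus parallel to a component of $\partial S$ is \emph{peripheral}. All other domains are \emph{essential}.

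Fix one \emph{model} for each homeomorphism type of domain. A \emph{chart} is an isotopy class of orientation preserving homeomorphisms $e$ from a model $V$ onto a domain of $S$. It induces a homomorphism $e_*\colon P(V)\to P(S)$, and we say the elements of its image are \emph{supported} on $e(V)$.
\end{definition}

We write $Y\subseteq Z$ if $Y$ can be isotoped into $Z$, and we then call $Y$ and $Z$ \emph{nested}. This includes the case that $Y$ is an annulus parallel to a component of $\partial Z$. Two domains are \emph{disjoint} if they have disjoint representatives, so such an annulus is both nested with and disjoint from $Z$. Elements supported on disjoint domains commute, and each fixes the other domain. Domains that are neither nested nor disjoint \emph{overlap}. If $Y\subsetneq Z$, then $\xi(Y)<\xi(Z)$.

\begin{lemma}\label{lem:charts}
Let $e\colon V\to S$ and $e'\colon V'\to S$ be charts with $e'(V')\subseteq e(V)$. Then $e'_*=e_*\circ\theta$, where $\theta\colon P(V')\to P(V)$ is induced by a chart of $V$, or is conjugation by an element of $M(V)$.
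\end{lemma}

\begin{proof}
Isotope $e'$ into $e(V)$ and consider $e^{-1}e'$. If the inclusion is proper, this is a chart. Otherwise $V'=V$, and we may arrange that it is a homeomorphism respecting the boundary parametrizations.
\end{proof}

The second case is our reason for working with $M(V)$. When $V$ is an annulus, $\theta$ is the identity.

A curve \emph{misses} a domain if it can be isotoped off it, and \emph{cuts} it otherwise. The \emph{pieces} of a curve $c$ are the annulus around $c$, the peripheral annuli, and the large components of $S$ cut along $c$. They are pairwise disjoint, and every domain missed by $c$ lies in one of them. The elements supported on the pieces generate a finite index subgroup $N_c$ of $\Stab_{M(S)}(c)$.

\subsection{Curve graphs and subsurface projections}
Let $S$ be large. The curve graph $\C(S)$, which is the Farey graph if $\xi(S)=1$, is connected and hyperbolic \cite{MM1}. We denote its metric by $d$ and fix an integer $\delta\geq1$ such that Gromov products satisfy
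\begin{equation}\label{eq:hyp}
(x|z)_p\geq\min\{(x|y)_p,(y|z)_p\}-\delta .
\end{equation}
The group $M(S)$ has finitely many orbits of vertices and edges. Let $O$ contain one curve from each orbit, fix $o\in O$, and fix a finite set of curves $\mu\supseteq O$ that fills $S$. For $u\in M(S)$ put $\|u\|=d(o,uo)$. If $u$ is the $k$-th power of the Dehn twist in an annulus, put $\|u\|=|k|$.

For an essential domain $Y$, let $\partial Y$ be the set of its boundary components that are curves. Let $d_Y(\alpha,\beta)$ be the diameter of the union of the subsurface projections of $\alpha$ and $\beta$ to $\C(Y)$. Here a mapping class $x$ stands for the set $x\mu$. These quantities are equivariant and satisfy the triangle inequality. For a fixed finite set of curves, the diameter of the projection is bounded independently of $Y$. There is a constant $E\geq1$ with the following properties; see \cite[Sections 2 and 3]{MM2} and, for (P3), \cite[Theorem 4.3]{Behrstock}.

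\begin{itemize}
\item[(P1)] The projection of $x\mu$, or of a set of disjoint curves, has diameter at most $E$.
\item[(P2)] (Bounded geodesic image) If all vertices of a geodesic in $\C(S)$ cut $Y$, its projection to $\C(Y)$ has diameter at most $E$.
\item[(P3)] (Behrstock inequality) If $Y$ and $Z$ overlap, each is cut by the boundary of the other. If $\alpha$ is a mapping class or a curve cutting $Y$, and $d_Y(\alpha,\partial Z)>E$, then $\alpha$ cuts $Z$ and $d_Z(\alpha,\partial Y)\leq E$.
\item[(P4)] If $Y$ and $Z$ are disjoint and not nested, and $w$ is supported on $Z$, then $d_Y(x,wx)\leq E$ for all $x\in M(S)$.
\end{itemize}
Finally, a chart $e$ with essential image $Y$ satisfies
\begin{equation}\label{eq:move}
d_Y(1,e_*u)\geq\|u\|-C_e\qquad\text{for all }u\in P(V),
\end{equation}
where $C_e$ depends only on $e$. For large $V$ this holds because $e$ identifies $\C(V)$ with $\C(Y)$ equivariantly. For annuli it is the usual estimate for powers of a Dehn twist.

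\section{Geodesics for products of reducible mapping classes}\label{sec:shape}

Fix a large surface $S$. In this section we find geodesics in $\C(S)$ for elements written in the following form.

\begin{definition}[Expressions and shapes]
An \emph{expression} for $g\in M(S)$ is a factorization
\[
g=w_1w_2\cdots w_r\,b,\qquad w_i=(e_i)_*(u_i),
\]
where $r\geq0$, each $e_i\colon V_i\to S$ is a chart, $u_i\in P(V_i)$, and $b\in M(S)$. We call the $w_i$ its \emph{factors}, the $u_i$ its \emph{entries}, and $\tau=(e_1,\dots,e_r;b)$ its \emph{shape}. We write $Y_i=e_i(V_i)$.

A pair of indices $i\neq j$ is \emph{mergeable} if $Y_j\subseteq Y_i$ and $Y_j$ is disjoint from $Y_k$ for all $k$ strictly between $i$ and $j$. A shape is \emph{reduced} if it has no mergeable pair.
\end{definition}

Since $b\,e_*(u)=(b\circ e)_*(u)\,b$, a product of expressions is an expression with the same entries. Its shape depends only on the shapes being multiplied.

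\begin{definition}[Itineraries]
An \emph{itinerary} of length $\ell$ for $Y_1,\dots,Y_r$ is an edge path $c_0,\dots,c_\ell$ in $\C(S)$ together with a function $\nu\colon\{1,\dots,r\}\to\{0,\dots,\ell\}$ such that
\begin{itemize}
\item $c_{\nu(i)}$ misses $Y_i$ for every $i$;
\item $\nu(i)\leq\nu(k)$ whenever $i<k$ and $Y_i,Y_k$ are not disjoint.
\end{itemize}
\end{definition}

An itinerary does not depend on the entries. Given any entries, let $G_j$ be the product, in the original order, of the $w_i$ with $\nu(i)=j$. Then $w_1\cdots w_r=G_0\cdots G_\ell$ and $G_jc_j=c_j$. Hence the curves
\[
v_j=G_0\cdots G_{j-1}c_j=G_0\cdots G_jc_j
\]
form an edge path from $c_0$ to $w_1\cdots w_rc_\ell$. We call it the \emph{realization} of the itinerary.

\begin{theorem}[The shape determines the distance]\label{thm:shape}
For each reduced shape $\tau$ there is an integer $L(\tau)$ with the following property. Suppose $g$ has an expression of shape $\tau$ with $\|u_i\|\geq L(\tau)$ for every $i$. Then:
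\begin{enumerate}
\item If $r\geq1$, then $g\neq1$.
\item For $a,a'\in O$, the distance $d(a,ga')$ is the least length of an itinerary from $a$ to $ba'$.
\end{enumerate}
\end{theorem}

An expression satisfying the hypotheses of Theorem \ref{thm:shape} will be called \emph{clean}. We define $L(\tau)$ now and complete the proof at the end of the section. Put
\[
x_i=w_1\cdots w_{i-1}\quad(1\leq i\leq r+1),\qquad Z_i=x_iY_i=x_{i+1}Y_i .
\]
Thus $x_{i+1}x_i^{-1}$ is supported on $Z_i$. Choose $C\geq E$, depending only on $\tau$, that bounds $d_W(1,b)$ for all essential $W$ and bounds $d_W(1,\partial Y_i)$ whenever $\partial Y_i$ cuts $W$. By equivariance,
\begin{equation}\label{eq:short}
d_W(x_i,\partial Z_i)\leq C\quad\text{and}\quad d_W(x_{i+1},\partial Z_i)\leq C\qquad\text{whenever $\partial Z_i$ cuts $W$.}
\end{equation}
Let $R=(r+2)C$. Using \eqref{eq:move}, choose $L(\tau)$ so large that clean expressions satisfy
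\begin{equation}\label{eq:long}
d_{Z_i}(x_i,x_{i+1})\geq100R\qquad\text{whenever $Y_i$ is essential.}
\end{equation}
The twists about the components of $\partial S$ freely generate a free abelian group. If $b$ lies in this group, we also require $L(\tau)$ to exceed the absolute values of its coordinates.

\subsection{Large projections}
We first compare disjointness of the $Y_i$, which is visible in the shape, with disjointness of the $Z_i$.

\begin{lemma}\label{lem:slide}
Let $i\leq j$. The domain $Z_j$ is disjoint from each of $Z_i,\dots,Z_{j-1}$ if and only if $Y_j$ is disjoint from each of $Y_i,\dots,Y_{j-1}$, and then $Z_j=x_iY_j$. Similarly, $Z_i$ is disjoint from each of $Z_{i+1},\dots,Z_j$ if and only if $Y_i$ is disjoint from each of $Y_{i+1},\dots,Y_j$, and then $Z_i=x_{j+1}Y_i$.
\end{lemma}

\begin{proof}
If $Z_j=x_{k+1}Y_j$, then $x_{k+1}$ carries the pair $(Y_k,Y_j)$ to $(Z_k,Z_j)$. If either pair is disjoint, then both are, $w_k$ fixes $Y_j$, and $Z_j=x_kY_j$. The first statement follows by downward induction from $k=j-1$. The second is symmetric.
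\end{proof}

\begin{lemma}[No cancellation]\label{lem:large}
In a clean expression, no two of the domains $Z_1,\dots,Z_r$ are nested. Moreover, if $Z_i$ is essential, then
\begin{equation}\label{eq:still}
d_{Z_i}(x_k,x_i)\leq R\ \text{ for }k\leq i,\qquad d_{Z_i}(x_{i+1},x_k)\leq R\ \text{ for }k\geq i+1 .
\end{equation}
\end{lemma}

\begin{proof}
A peripheral $Y_j$ is disjoint from every domain and is fixed by every $x_k$. As the shape is reduced, $Z_j$ is then nested with no other $Z_i$. Since $w_j$ is central in $P(S)$ and acts trivially on curves, we may discard such factors and assume that all $Y_i$ are essential.

We prove by induction on $t-s$ that no two of $Z_s,\dots,Z_t$ are nested, and that \eqref{eq:still} holds for $s\leq i\leq t$ and $s\leq k\leq t+1$. The case $s=t$ is (P1), so let $s<t$.

For the first claim we need only consider $Z_s$ and $Z_t$. Suppose they are nested. If the smaller of them were disjoint from all $Z_k$ with $s<k<t$, then Lemma \ref{lem:slide} would show that $s$ and $t$ form a mergeable pair. So some such $Z_k$ is disjoint from neither $Z_s$ nor $Z_t$. By induction it overlaps both, and by induction and \eqref{eq:short},
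\[
d_{Z_k}(x_k,\partial Z_s)\leq R+C,\qquad d_{Z_k}(x_{k+1},\partial Z_t)\leq R+C .
\]
The boundaries of nested domains are disjoint. Hence $d_{Z_k}(x_k,x_{k+1})\leq2R+3C$, contradicting \eqref{eq:long}.

For the second claim the new quantities are $d_{Z_s}(x_{s+1},x_{t+1})$ and $d_{Z_t}(x_s,x_t)$. The two are bounded in the same way, so we treat the first. If $Z_s$ is disjoint from all of $Z_{s+1},\dots,Z_t$, then (P4) gives the bound $rE$. Otherwise let $j\in\{s+1,\dots,t\}$ be the least index for which $Z_j$ overlaps $Z_s$. By (P4) and \eqref{eq:short},
\[
d_{Z_s}(x_{s+1},\partial Z_j)\leq rE+C .
\]
The induction hypothesis for the indices $s+1,\dots,t$ and \eqref{eq:long} give $d_{Z_j}(x_{s+1},x_{t+1})\geq98R$. Therefore $d_{Z_j}(\partial Z_s,x_{t+1})\geq98R-C>E$, and (P3) gives $d_{Z_s}(\partial Z_j,x_{t+1})\leq E$. Altogether $d_{Z_s}(x_{s+1},x_{t+1})\leq(r+1)E+C\leq R$.
\end{proof}

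Suppose two consecutive factors have disjoint supports. Exchanging them changes neither $g$ nor the domain $Z_i$ attached to any factor. By Lemmas \ref{lem:slide} and \ref{lem:large}, the new shape is still reduced. Thus \eqref{eq:short}, \eqref{eq:long}, and \eqref{eq:still} remain valid, with the same constants, after any sequence of such exchanges.

\subsection{From geodesics to itineraries}
Fix a clean expression and an index $i$ with $Z_i$ essential. Call a curve $v$ \emph{early for $i$} if it misses $Z_i$ or satisfies $d_{Z_i}(v,x_i)\leq10R$. Call it \emph{late for $i$} if it misses $Z_i$ or satisfies $d_{Z_i}(v,x_{i+1})\leq10R$.

\begin{lemma}\label{lem:itinerary}
Let $v_0,\dots,v_\ell$ be a geodesic in $\C(S)$. Suppose $v_0$ is early and $v_\ell$ is late for each $i\in\{s,\dots,t\}$ with $Z_i$ essential. Then $x_s^{-1}v_0,\dots,x_s^{-1}v_\ell$ is the realization, using $w_s,\dots,w_t$, of an itinerary for $Y_s,\dots,Y_t$.
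\end{lemma}

\begin{proof}
By (P2) and \eqref{eq:long}, each essential $Z_i$ with $s\leq i\leq t$ is missed by some $v_j$. Peripheral domains are missed by every curve. Let $\nu(i)$ be the least $j$ such that $v_j$ misses $Z_i$.

Suppose $i<k$, the domains $Z_i$ and $Z_k$ overlap, and $\nu(k)<\nu(i)$. Then $v_0,\dots,v_{\nu(k)}$ all cut $Z_i$, and the last of them is disjoint from $\partial Z_k$. So $d_{Z_i}(x_i,\partial Z_k)\leq10R+2E$ by (P1) and (P2). But $d_{Z_i}(x_{i+1},\partial Z_k)\leq R+C$ by \eqref{eq:short} and \eqref{eq:still}, contradicting \eqref{eq:long}. Since there are no nested pairs, we conclude that $Z_i$ and $Z_k$ are disjoint whenever $i<k$ and $\nu(k)<\nu(i)$.

Sort $w_s,\dots,w_t$ according to $\nu$ by repeatedly exchanging two consecutive factors that are out of order. At each exchange the two domains $Z_i,Z_k$ are disjoint. Hence $Y_i,Y_k$ are disjoint by Lemma \ref{lem:slide}, and the exchange preserves all of $Z_s,\dots,Z_t$. Every pair that is out of order is exchanged at some stage, so $\nu$ satisfies the second condition for an itinerary.

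After sorting, the product reads $G_0\cdots G_\ell$. Put $c_j=(x_sG_0\cdots G_{j-1})^{-1}v_j$. If $w_i$ is the first factor of $G_j$, then $Z_i=x_sG_0\cdots G_{j-1}Y_i$, so $c_j$ misses $Y_i$ and is fixed by $w_i$. Continuing through the factors of $G_j$ in order, we find that $c_j$ misses all their supports and is fixed by $G_j$. Therefore $x_sG_0\cdots G_j$ carries $(c_j,c_{j+1})$ to $(v_j,v_{j+1})$, and $c_0,\dots,c_\ell$ is an edge path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
If some $Z_i$ is essential, then $d_{Z_i}(1,g)\geq98R-C>E$ by \eqref{eq:long} and \eqref{eq:still}, so $g\neq1$. Otherwise the $w_i$ are powers of twists about distinct components of $\partial S$. If $r\geq1$, their product differs from $b^{-1}$ by the choice of $L(\tau)$. This proves (1).

An itinerary from $a$ to $ba'$ is realized by a path from $a$ to $ga'$, so its length is at least $d(a,ga')$. Since $a,a'\in\mu$, the estimates \eqref{eq:still} show that $a$ is early and $ga'$ is late for every essential factor. Lemma \ref{lem:itinerary}, applied to a geodesic from $a$ to $ga'$, gives an itinerary from $a$ to $ba'$ of length $d(a,ga')$.
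\end{proof}

\section{Multiplication at constant amortized cost}\label{sec:records}

We now build the data structure on which all of our algorithms run. Its instances are called \emph{records}. A record \emph{over $V$} represents an element of $M(V)$ if $V$ is large and an element of $P(V)$ if $V$ is an annulus. It is a doubly linked list whose cells may point to records over models of smaller complexity. Its \emph{size} is the length of this list, not counting the records it points to. A \emph{stored expression} consists of a shape together with a record for each entry. Only finitely many shapes will occur in any one algorithm, so a shape is a symbol of the alphabet.

\begin{theorem}[Records]\label{thm:records}
Let $S$ be a large surface or an annulus. There is a class of records over $S$, with a potential bounded by a constant times the memory occupied, such that the following hold.
\begin{enumerate}
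\item A record of size $m$ represents an element $u$ with $\|u\|\geq m-1$.
\item \textup{(Open)} For each $L$, a record of size at most $L$ can be converted, at amortized cost $O_L(1)$, into a stored expression whose shape lies in a finite set depending on $L$.
\item \textup{(Create)} For each shape $\tau$, a stored expression of shape $\tau$ can be converted into a record at amortized cost $O_\tau(1)$.
\item \textup{(Multiply)} Records for $u$ and $u'$ can be converted into a record for $uu'$ at amortized cost $O(1)$.
\end{enumerate}
\end{theorem}

For an annulus, an expression has no factors and is just an element $b\in P(S)$. A record for the $k$-th power of the twist is a sign and a list of $|k|$ cells. We multiply by concatenating the lists if the signs agree and by deleting cells in pairs if they do not. The theorem holds with a suitable multiple of $|k|$ as the potential.

For the rest of this section $S$ is large, and we assume the theorem for all models of smaller complexity. The potential of a stored expression is the sum of the potentials of its entries.

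\subsection{Cleaning an expression}
The basic operation absorbs one factor into another.

\begin{lemma}[Absorption]\label{lem:absorb}
Fix charts $e,e'$ with $e'(V')\subseteq e(V)$. At amortized cost $O_{e,e'}(1)$, records for $u\in P(V)$ and $u'\in P(V')$ can be converted into a record for an element $u''\in P(V)$ with $e_*(u'')=e_*(u)\,e'_*(u')$. The same holds for the product in the other order.
\end{lemma}

\begin{proof}
Let $\theta$ be given by Lemma \ref{lem:charts}. If $\theta$ is induced by a chart, then $\theta(u')$ is an expression over $V$ of fixed shape, and we apply Create. If $\theta$ is conjugation by a fixed element, we create records for this element and its inverse and apply Multiply twice. In either case we obtain a record for $\theta(u')$, which we multiply with the record for $u$.
\end{proof}

\begin{proposition}[Cleaning]\label{prop:clean}
For each shape $\tau$, a stored expression of shape $\tau$ can be converted, at amortized cost $O_\tau(1)$, into a clean stored expression for the same element. The resulting shape lies in a finite set depending only on $\tau$.
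\end{proposition}

\begin{proof}
Repeat the following, where $\sigma$ denotes the current shape.
\begin{itemize}
\item If $\sigma$ has a mergeable pair $i,j$ with $Y_j\subseteq Y_i$, commute $w_j$ next to $w_i$ and absorb it into $w_i$.
\item If $\sigma$ is reduced and the record for some $u_i$ has size at most $L(\sigma)$, open this record. We obtain $u_i=(f_1)_*(u'_1)\cdots(f_k)_*(u'_k)\,b'$. Here $b'\in P(V_i)$, because $u_i$ and the other terms lie in $P(V_i)$. Replace $w_i$ by the expression
\[
(e_if_1)_*(u'_1)\cdots(e_if_k)_*(u'_k)\,(e_i)_*(b').
\]
\item Otherwise stop. The expression is clean by Theorem \ref{thm:records}(1).
\end{itemize}
Each step deletes a factor or replaces it with factors of smaller complexity. List the numbers of factors of each complexity, starting with the highest. This list decreases lexicographically at each step, so there is no infinite sequence of steps. Moreover, each shape has only finitely many possible successors. By K\"onig's lemma, the tree of all possible sequences of shapes starting at $\tau$ is finite. It can therefore be built into the program, together with the numbers $L(\sigma)$. Each step has bounded amortized cost, since comparing a size with $L(\sigma)$ requires visiting at most $L(\sigma)+1$ cells.
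\end{proof}

\subsection{Cutting an expression into blocks}
Cleaning can make a shape more complicated. To prevent this from accumulating, we use an itinerary to return to a fixed finite set of shapes.

For each $a\in O$, fix a chart for every piece of $a$. A \emph{standard term} is an expression with $b=1$ that has one factor for each of these charts. Each element of $N_a$ is given by a standard term. There are finitely many orbits of oriented edges in $\C(S)$, and $N_a$ has finite index in the stabilizer of $a$. Hence there is a finite set $T\subseteq M(S)$ such that
\begin{equation}\label{eq:cosets}
a,a'\in O\ \text{ and }\ d(a,ha')\leq1\quad\Longrightarrow\quad h\in N_aTN_{a'} .
\end{equation}
Put $D=10\delta$.

\begin{definition}[Blocks]
A \emph{block} from $a\in O$ to $a'\in O$ is a stored expression for an element $g$ with $d(a,ga')<2D$ that is a product of at most $8D+7$ standard terms and elements of $T$. The number $d(a,ga')$ is the \emph{length} of the block. It is stored along with $a$ and $a'$. A block is \emph{short} if its length is less than $D$.
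\end{definition}

Blocks have only finitely many shapes, so each occupies one cell with pointers to its entries.

\begin{proposition}[Cutting]\label{prop:cut}
Fix a shape $\tau$ and curves $a,a'\in O$. Given a stored expression of shape $\tau$ for $g$, we can compute $\ell=d(a,ga')$ at amortized cost $O_\tau(1)$, retaining a stored expression for $g$. The number $\ell$ is bounded in terms of $\tau$.

Suppose further that $\ell=\ell_1+\dots+\ell_k$ with $0<\ell_i<2D$, or that $k=1$ and $\ell=\ell_1=0$. At amortized cost $O_\tau(1)$ we can then write $g=g_1\cdots g_k$, where $g_i$ is a block of length $\ell_i$ from $a_{i-1}$ to $a_i$, with $a_0=a$ and $a_k=a'$.
\end{proposition}

\begin{proof}
Clean the expression to obtain $g=w_1\cdots w_rb$. For each of the finitely many possible clean shapes, the program contains a shortest itinerary $c_0,\dots,c_\ell$ from $a$ to $ba'$. It also contains elements $h_j\in M(S)$ and $o_j\in O$ with $c_j=h_jo_j$. Necessarily $o_0=a$ and $o_\ell=a'$. By Theorem \ref{thm:shape}, $\ell=d(a,ga')$ and the realization $v_0,\dots,v_\ell$ is a geodesic. We have
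\[
g=h_0\,(h_0^{-1}G_0h_0)\,(h_0^{-1}h_1)\,(h_1^{-1}G_1h_1)\cdots(h_\ell^{-1}G_\ell h_\ell)\,(h_\ell^{-1}b).
\]
Each factor of $h_j^{-1}G_jh_j$ has support missed by $o_j$, and so contained in a piece of $o_j$. Starting with the standard term whose entries are trivial, we absorb these factors one at a time. Since the pieces are disjoint, this turns $h_j^{-1}G_jh_j$ into a standard term.

The elements $h_0$, $h_j^{-1}h_{j+1}$, and $h_\ell^{-1}b$ depend only on the clean shape. By \eqref{eq:cosets}, each is a product of two standard terms and one element of $T$, and we create records for the entries of these terms.

Now cut the product just after the term $h_j^{-1}G_jh_j$ for $j=\ell_1,\ \ell_1+\ell_2,\ \dots,\ \ell-\ell_k$. The part before such a cut is $G_0\cdots G_jh_j$, which carries $o_j$ to $v_j$. Hence the $i$-th segment has length $\ell_i$. It consists of at most $4\ell_i+7$ terms, so it is a block.
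\end{proof}

\subsection{Chains and their repair}

\begin{definition}[Chains and records]
A \emph{chain} is a doubly linked list of blocks $g_1,\dots,g_m$, where $m\geq1$ and $g_i$ goes from $a_{i-1}$ to $a_i$. It represents $g_1\cdots g_m$. Its \emph{vertices} are the curves $p_i=g_1\cdots g_ia_i$, and the length of $g_i$ is $\ell_i=d(p_{i-1},p_i)$. The indices $0<i<m$ are called \emph{joints}. Each joint has an \emph{age} in $\{0,1,2,3\}$, and we require that
\begin{equation}\label{eq:age}
\text{if the joint $i$ has age $k\leq2$, then }\ \ell_i,\ell_{i+1}\geq D\ \text{ and }\ (p_{i-1}|p_{i+1})_{p_i}\leq k\delta .
\end{equation}
A chain is \emph{taut} if it has no joint of age $3$. A \emph{record} over $S$ is a taut chain with $a_0=a_m=o$.
\end{definition}

Nothing is required at a joint of age $3$. For taut chains we have the usual local-to-global estimate.

\begin{lemma}\label{lem:taut}
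In a taut chain, $(p_j|p_k)_{p_i}\leq4\delta$ for $j<i<k$. If $m\geq2$, then $d(p_j,p_k)\geq4\delta(k-j)$ for $j<k$.
\end{lemma}

\begin{proof}
Fix $j$. We show by induction on $i>j$ that $(p_j|p_{i+1})_{p_i}\leq3\delta$. For $i=j+1$ this is \eqref{eq:age}. If it holds for $i-1$, then
\[
(p_j|p_{i-1})_{p_i}=\ell_i-(p_j|p_i)_{p_{i-1}}\geq7\delta .
\]
Since $(p_{i-1}|p_{i+1})_{p_i}\leq2\delta$, the claim for $i$ follows from \eqref{eq:hyp}. It gives $d(p_j,p_{i+1})\geq d(p_j,p_i)+D-6\delta$, which proves the distance bound. By symmetry $(p_{i+1}|p_k)_{p_i}\geq7\delta$ for $k>i$, and one more application of \eqref{eq:hyp} gives $(p_j|p_k)_{p_i}\leq4\delta$.
\end{proof}

To \emph{repair} a joint $i$ of age $3$, multiply the expressions $g_i$ and $g_{i+1}$ and apply Proposition \ref{prop:cut}. This computes $\ell=d(p_{i-1},p_{i+1})\leq\ell_i+\ell_{i+1}\leq4D-2$.
\begin{itemize}
\item If $\ell<2D$, replace the two blocks by one block of length $\ell$.
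\item If $\ell\geq2D$, replace them by two blocks of lengths $\lfloor\ell/2\rfloor$ and $\lceil\ell/2\rceil$, and give the new joint age $0$.
\end{itemize}
Call the repair \emph{mild} if neither old block was short and $\ell=\ell_i+\ell_{i+1}$. After a mild repair, increase by one the age of each of the at most two neighboring joints, unless that age is already $3$. After any other repair, set the ages of these joints to $3$.

Define
\[
\Psi=8\,(\text{sum of the lengths of the blocks})+4\,(\text{number of short blocks})+(\text{sum of the ages}).
\]

\begin{lemma}\label{lem:repair}
A repair produces a chain representing the same element, and it decreases $\Psi$ by at least $1$.
\end{lemma}

\begin{proof}
Only the vertex $p_i$ is changed or removed. A new joint satisfies \eqref{eq:age}, because its vertex lies on a geodesic from $p_{i-1}$ to $p_{i+1}$ at distance at least $D$ from both ends.

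It remains to check a neighboring joint, say $i-1$, whose age increases from $k\leq1$ to $k+1$ in a mild repair. Let $p'$ be the vertex replacing $p_i$. Both $p_i$ and $p'$ lie on geodesics from $p_{i-1}$ to $p_{i+1}$, at distance at least $D$ from $p_{i-1}$. So $(p_i|p')_{p_{i-1}}\geq D-\delta$ by \eqref{eq:hyp}. Therefore
\[
k\delta\geq(p_{i-2}|p_i)_{p_{i-1}}\geq\min\{(p_{i-2}|p')_{p_{i-1}},\,9\delta\}-\delta ,
\]
and $(p_{i-2}|p')_{p_{i-1}}\leq(k+1)\delta$, as required.

A mild repair leaves the first two terms of $\Psi$ unchanged and changes the sum of the ages by at most $-3+2$. Any other repair changes the sum of the ages by at most $-3+6=3$. If $\ell<\ell_i+\ell_{i+1}$, then the total length drops and at most one short block is produced, so $\Psi$ changes by at most $-8+4+3$. In the remaining case $\ell=\ell_i+\ell_{i+1}$ and an old block was short. If exactly one was short, no new block is short. If both were, at most one new block is. So $\Psi$ changes by at most $-4+3$.
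\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:records}]
A product of two blocks has one of finitely many shapes. By Proposition \ref{prop:cut}, there is a constant $A$ that bounds the number of steps in a repair plus the change in the potentials of the entries. Define the potential of a chain to be $A\Psi$ plus the sum of the potentials of the entries of its blocks. By induction this is at most a constant times the memory occupied. By Lemma \ref{lem:repair}, a repair has amortized cost at most $0$.

To \emph{tighten} a chain, repair joints of age $3$ until none remain. We keep pointers to these joints on a stack, pushing a joint when it reaches age $3$. This takes a bounded number of steps per repair, which we include in $A$. Tightening terminates because $\Psi\geq0$, and it has amortized cost $O(1)$ once the stack is set up.

Item (1) follows from Lemma \ref{lem:taut}. For Open, multiply the at most $L$ blocks as expressions, which does not increase the potential. For Create, use Proposition \ref{prop:cut} with $a=a'=o$ to cut the expression into blocks of length at most one, give every joint age $3$, and tighten. For Multiply, concatenate the two lists, give the new joint age $3$, and tighten. Before tightening, $\Psi$ has increased by $O_\tau(1)$ in the first case and by $3$ in the second.

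These operations use only finitely many shapes over $S$. They call only finitely many versions of Open and Create over models of smaller complexity. By induction the whole procedure is a finite program with a finite alphabet.
\end{proof}

\section{The word problem and the Nielsen--Thurston type}\label{sec:word}

Let $S$ be large. Given a word of length $n$, we create a record for each letter and multiply these records in order. By Theorem \ref{thm:records}, this produces a record for $g$ in time $O(n)$. Its potential and the memory it occupies are $O(n)$.

\begin{proof}[Proof of Theorem \ref{thm:word}]
If $S$ is not large, then $\Mod(S)$ is virtually abelian or virtually free, and the result is classical. Otherwise compute a record for $g$. If its size is at least two, then $go\neq o$, so $g\neq1$. If its size is one, open it and clean the resulting expression. By Theorem \ref{thm:shape}(1), $g=1$ if and only if the clean shape has $r=0$ and $b=1$. Only finitely many shapes can occur, so this is read from a table.
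\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:braid}]
Each of these groups is a finitely generated subgroup of some $\Mod(S)$. Replace each generator by a fixed word in the generators of $\Mod(S)$ and apply Theorem \ref{thm:word}.
\end{proof}

The Nielsen--Thurston type is detected by tightening a chain that has been closed up into a cycle.

\begin{proof}[Proof of Theorem \ref{thm:NT}]
Periodic and reducible classes have bounded orbits in $\C(S)$. On the other hand, there is $c=c(S)>0$ such that every pseudo-Anosov class has stable translation length at least $c$. This is proved in \cite{MM1}, and is elementary for the Farey graph. Fix an integer $k\geq4D/c$ and compute a record for $g^k$.

Join its last block to its first by a joint of age $3$. The resulting cyclic list describes a bi-infinite periodic chain, whose vertices satisfy $p_{i+m}=g^kp_i$. As long as there are at least three blocks and a joint of age $3$, repair such a joint. Since $m\geq3$, this joint and its two neighbors are distinct, and the proof of Lemma \ref{lem:repair} applies equivariantly. So the process stops in time $O(n)$.

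If it stops with at most two blocks, then $g^k$ moves a curve by less than $4D$, and $g$ is not pseudo-Anosov. Otherwise the bi-infinite chain is taut. By Lemma \ref{lem:taut}, $g^k$ has unbounded orbits, and $g$ is pseudo-Anosov.

It remains to recognize periodic classes. Their orders on the interior of $S$ divide a fixed integer $q$. If $g$ is periodic, then $g^q$ is a product of boundary twists and commutes with $P(S)$. Conversely, an element that commutes with $P(S)$ fixes every curve, and so has finite order on the interior. Thus it suffices to test, using Theorem \ref{thm:word}, whether $g^q$ commutes with each element of a finite generating set for $P(S)$.
\end{proof}

\section{Applications to stable subgroups and the curve graph}\label{sec:applications}

\subsection{Membership in stable subgroups}
A finitely generated subgroup is \emph{stable} if it is undistorted and any two quasi-geodesics with the same endpoints in the subgroup stay within a distance that depends only on their constants. For the surfaces in Theorem \ref{thm:membership}, the stable subgroups are the convex cocompact ones \cite{DT}. These in turn are the finitely generated subgroups whose orbit maps to $\C(S)$ are quasi-isometric embeddings \cite{KL,Hamenstadt}. We will decide membership by descent in the curve graph, guided by the following estimate.

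\begin{lemma}\label{lem:estimate}
Fix $h\in M(S)$. Given a record for $x$, we can compute a number within $10\delta$ of $\|xh\|-\|x\|$ at amortized cost $O_h(1)$, retaining a record for $x$.
\end{lemma}

\begin{proof}
Choose $J$ with $4\delta J\geq\|h\|+10\delta$. Detach the last $J$ blocks, or all the blocks if there are at most $J$. Let $p$ be the vertex at which they begin, and multiply them into a single expression. We use Proposition \ref{prop:cut} to compute $d(p,xo)$, multiply the expression by $h$, and use the proposition again to compute $d(p,xho)$. We then multiply by $h^{-1}$, cut into blocks, reattach them with joints of age $3$, and tighten. Only finitely many shapes occur, and $\Psi$ increases by $O_h(1)$ before tightening. So the amortized cost is $O_h(1)$.

We output $d(p,xho)-d(p,xo)$. If all the blocks were detached, then $p=o$ and this is exact. Otherwise Lemma \ref{lem:taut} gives $(o|xo)_p\leq4\delta$ and
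\[
(xo|xho)_p\geq d(p,xo)-\|h\|\geq10\delta .
\]
Hence $(o|xho)_p\leq5\delta$ by \eqref{eq:hyp}. The error is twice the difference between $(o|xho)_p$ and $(o|xo)_p$, which is at most $10\delta$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:membership}]
Geodesics in a Cayley graph of $H$ map to uniform quasi-geodesics in $\C(S)$, and these stay uniformly close to geodesics. Consider stepping back a large fixed distance along a geodesic of $H$ from $1$ to $x$. We see that there are finite sets $B,F\subseteq H$ such that each $x\in H\setminus F$ satisfies $\|xh\|\leq\|x\|-100\delta$ for some $h\in B$.

Start with a record for $x=g$. Apply Lemma \ref{lem:estimate} to each $h\in B$. If some estimate is at most $-50\delta$, replace $x$ by $xh$ and repeat. Otherwise stop. Each round has bounded amortized cost, and each replacement decreases $\|x\|$. Since $\|g\|=O(n)$, we stop in time $O(n)$ at an element $x=gh_1\cdots h_t$ with $t=O(n)$.

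If $g\in H$, then $x\in H$, and since we stopped, $x\in F$. Conversely, if $x\in F$, then $g=xh_t^{-1}\cdots h_1^{-1}$ lies in $H$, and this formula writes $g$ in the generators of $H$. We decide whether $x\in F$ by applying Theorem \ref{thm:word} to $|F|$ words of length $O(n)$.
\end{proof}

\subsection{Exact distances}
A record gives only a quasi-geodesic. To find the exact distance we place finite sets of curves along it such that some geodesic meets all of them. We use the following consequence of Bowditch's theorem on tight geodesics \cite[Theorem 1.2]{Bowditch}. For the Farey graph it follows from the fact that the endpoints of each edge separate the graph.

\begin{theorem}[Bowditch]\label{thm:Bowditch}
For every $\rho$ there is $\ell_0$ with the following property. If $d(c,c')\geq\ell_0$, there is a finite set of curves $F$ such that each curve within $\rho$ of $c$ is joined to each curve within $\rho$ of $c'$ by some geodesic that meets $F$.
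\end{theorem}

Itineraries allow us to choose this finite set uniformly over all entries. A \emph{prefix} of an expression is an initial subproduct of $w_1\cdots w_r$ after some exchanges of consecutive factors with disjoint supports. It is specified by a subset $I\subseteq\{1,\dots,r\}$, and we denote it by $w_I$.

\begin{lemma}[Checkpoints]\label{lem:checkpoints}
There is $\ell_1$ with the following property. Let $\tau$ be a reduced shape and let $a,a'\in O$. There is a finite set $\mathcal F$ of pairs $(I,c)$, with $I$ specifying a prefix and $c$ a curve, such that the following holds for every clean expression $g$ of shape $\tau$ with $d(a,ga')\geq\ell_1$. If $d(v,a)\leq10\delta$ and $d(v',ga')\leq10\delta$, then some geodesic from $v$ to $v'$ contains $w_Ic$ for some $(I,c)\in\mathcal F$.
\end{lemma}

\begin{proof}
Let $K=20\delta$ and $\ell_1=\ell_0+2K$, where $\ell_0\geq0$ is given by Theorem \ref{thm:Bowditch} for $\rho=30\delta$. Fix one clean expression of shape $\tau$ as a reference, and mark the objects attached to it with a star. Fix also a shortest itinerary $(c_0,\dots,c_\ell;\nu)$ from $a$ to $ba'$, with $\nu(i)=0$ when $Y_i$ is peripheral. By Theorem \ref{thm:shape}, both of its realizations $(v_j)$ and $(v_j^*)$ are geodesics. Sort the factors of both expressions according to $\nu$, and let $s,\dots,t$ be the indices with $K\leq\nu(i)\leq\ell-K$. Then $v_K=x_sc_K$ and $v_{\ell-K}=x_{t+1}c_{\ell-K}$, and likewise with stars. Put
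\[
y=x_s^*x_s^{-1}v,\qquad y'=x_{t+1}^*x_{t+1}^{-1}v' .
\]
These curves are within $30\delta$ of $v_K^*$ and $v_{\ell-K}^*$, respectively.

Let $s\leq i\leq t$. Every curve missing $Z_i$ is within distance $2$ of $v_{\nu(i)}$. So every vertex of a geodesic from $v$ to $a$ cuts $Z_i$. By (P2) and \eqref{eq:still}, we have $d_{Z_i}(v,x_i)\leq2R$ and $d_{Z_i}(v,x_s)\leq3R$. In the same way $d_{Z_i}(v',x_{i+1})\leq2R$ and $d_{Z_i}(v',x_{t+1})\leq3R$. In particular, $v$ is early and $v'$ is late for $i$.

We claim that $y$ cuts $Z_i^*$ and $d_{Z_i^*}(y,x_i^*)\leq4R$, and we argue by induction on $i$. Suppose first that $Z_i^*$ is disjoint from all of $Z_s^*,\dots,Z_{i-1}^*$. Lemma \ref{lem:slide} gives $Z_i^*=x_s^*Y_i$ and $Z_i=x_sY_i$. By equivariance $y$ cuts $Z_i^*$ and $d_{Z_i^*}(y,x_s^*)=d_{Z_i}(v,x_s)\leq3R$, so the claim follows from \eqref{eq:still}. Otherwise $Z_i^*$ overlaps some $Z_k^*$ with $s\leq k<i$. By induction and \eqref{eq:short}--\eqref{eq:still}, we have $d_{Z_k^*}(y,\partial Z_i^*)\geq94R$. Now (P3) shows that $y$ cuts $Z_i^*$ and $d_{Z_i^*}(y,\partial Z_k^*)\leq E$, whence $d_{Z_i^*}(y,x_i^*)\leq3R$. This proves the claim. Thus $y$ is early for $s,\dots,t$ in the reference expression, and by the symmetric argument $y'$ is late.

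By Lemma \ref{lem:itinerary}, every geodesic from $v$ to $v'$ comes from an itinerary for $Y_s,\dots,Y_t$ that runs from $x_s^{-1}v$ to $x_{t+1}^{-1}v'$. So does every geodesic from $y$ to $y'$, with the reference entries. Any such itinerary can be realized with either set of entries. Hence $d(v,v')=d(y,y')$, and the same itineraries give geodesics in both cases.

Theorem \ref{thm:Bowditch}, applied to $v_K^*$ and $v_{\ell-K}^*$, gives a finite set $F^*$ that is independent of $g$, $v$, and $v'$. Some geodesic from $y$ to $y'$ has a vertex in $F^*$. This vertex has the form $w_I^*c$, where $c$ is a vertex of the corresponding itinerary. Realizing this itinerary with the entries of $g$, we obtain a geodesic from $v$ to $v'$ through $w_Ic$. So we may take $\mathcal F=\{(I,c)\mid w_I^*c\in F^*\}$, which is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:distance}]
After multiplying $g$ on both sides by fixed elements of $M(S)$, we may assume $a,a'\in O$. Compute a record for $g$. Attach to its ends fixed chains for the identity from $a$ to $o$ and from $o$ to $a'$, with joints of age $3$, and tighten. This gives a taut chain with $p_0=a$ and $p_m=ga'$.

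Fix $J\geq\max\{\ell_1,100\}$. Divide the chain into consecutive \emph{windows} of $J$ blocks, with fewer than $J$ blocks left over. Multiply the blocks of each window and clean the product. By Lemma \ref{lem:taut} and \eqref{eq:hyp}, a geodesic from $p_0$ to $p_m$ passes within $10\delta$ of the ends of all the windows, in order, and the two ends of a window are at least $\ell_1$ apart. Apply Lemma \ref{lem:checkpoints} in each window and replace the corresponding subsegments of the geodesic. We obtain sets of curves $X_1,\dots,X_q$ of bounded cardinality, one for each window, such that some geodesic from $p_0$ to $p_m$ meets them all in order. With $X_0=\{p_0\}$ and $X_{q+1}=\{p_m\}$, we have
\[
d(a,ga')=\min\Big\{\sum_{k=0}^{q}d(z_k,z_{k+1})\ \Big|\ z_k\in X_k\Big\}.
\]

Each $d(z_k,z_{k+1})$ has the form $d(c,hc')$, where $c$ and $c'$ lie in a fixed finite set of curves. Here $h$ is the product of the part of one window that follows a prefix with a prefix of the next window. For $k=0$ the first of these is absent, and for $k=q$ the second is replaced by the leftover blocks. In all cases $h$ is an expression with one of finitely many shapes. Writing $c$ and $c'$ as fixed translates of curves in $O$, we compute this distance by applying Proposition \ref{prop:cut} to a copy of the expression. Making the copy has amortized cost proportional to the memory occupied by the blocks involved. Each window is copied a bounded number of times, so the total cost is $O(n)$.

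Finally, the distances $d(z_k,z_{k+1})$ are uniformly bounded. We can therefore find the minimum in one pass from left to right. At stage $k$ we keep the least partial sum in a unary counter, together with the bounded amount by which the best partial sum ending at each point of $X_k$ exceeds it.
\end{proof}

\end{document}
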